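\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage}
\usepackage[small]{titlesec}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Hyp}[Thm]{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\leqs}{\lesssim}

\title{Cavitation in Viscous, Compressible Fluids, With and Without Noise:\\ Formation of Vacuum from Uniform Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that finite energy weak solutions of the three dimensional compressible Navier--Stokes equations with constant viscosity can develop a vacuum of positive volume. The fluid occupies a ball, has any adiabatic exponent $\gamma>1$, and is either unforced or driven by a spherically symmetric noise. Its initial density is identically one. Its initial velocity is radial, with size $K|x|^{-1}\log\log(1/|x|)$ near the origin. Let $\nu$ be the longitudinal viscosity. For $K>27\nu/2$ we construct a global weak martingale solution whose density, almost surely and for all small $t>0$, vanishes on a ball of radius asymptotic to $3(\frac12Kt\log\log\frac1t)^{1/2}$. For $K<27\nu/2$ the same construction yields no vacuum at small times. The proof compares the velocity with a monotone field and computes the compression of each particle from a sticky particle limit.
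\end{abstract}

\section{Introduction}

Can a viscous gas which fills its container tear open and leave part of the container empty? We study this question for a density $\rho$ and a velocity $u$ which solve
\begin{equation}\label{system}
\begin{cases}
\partial_t\rho+\Div(\rho u)=0,\\
\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla P(\rho)-2\mu\Delta u-\lambda\nabla\Div u=\sum_k\rho\,\sigma_k(x)\dot\beta_k,\\
(\rho(0),(\rho u)(0))=(1,u_0)
\end{cases}
\end{equation}
on $(0,T]\times D$. Here $D$ is the unit ball of $\R^3$, $u=0$ on $\partial D$, and the $\beta_k$ are independent Brownian motions. The deterministic equations are the case $\sigma_k\equiv0$.

The theory of weak solutions to \eqref{system} is designed to tolerate vacuum, because the energy gives no lower bound on the density. We prove that vacuum does occur within this theory, starting from a uniform density.

\subsection{Hypotheses and Relevant Literature}

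We make three assumptions, on the fluid, the data and the noise.

\begin{Hyp}\label{H1}
$P(\rho)=\kappa\rho^\gamma$ with $\kappa>0$ and $\gamma>1$. The viscosities are constants with $\mu>0$ and $\nu:=2\mu+\lambda>0$.
\end{Hyp}

\begin{Hyp}\label{H2}
$u_0(x)=A(|x|)\,x/|x|^2$, where $A:(0,1]\to[0,\infty)$ is continuous and nonincreasing, $A(1)=0$, and
\[
\lim_{y\to0}\frac{A(y)}{\log\log(1/y)}=K\in(0,\infty).
\]
\end{Hyp}

\begin{Hyp}\label{H3}
Each $\sigma_k\in C^2(\overline D;\R^3)$ has the form $s_k(|x|)x/|x|$ and vanishes on $\partial D$. Moreover, $\sum_k|\sigma_k|_{C^2}<\infty$.
\end{Hyp}

The velocity $u_0$ belongs to $L^q(D)$ for every $q<3$, so the energy is finite. With $A(y)=K(\log\log(e/y)-M)_+$ and $M$ large, $u_0$ is as small as we wish in any one of these spaces.

Global weak solutions of the deterministic system were constructed by Lions \cite{Lions} for $\gamma\ge9/5$ and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. Jiang and Zhang \cite{JZ} treated all $\gamma>1$ under spherical symmetry. Recent preprints reach $\gamma>4/3$ on the torus \cite{HPZ} and $\gamma>9/8$ in $\R^3$ \cite{LZ} without symmetry. For the stochastic system, pathwise solutions with additive noise are due to Feireisl, Maslowski and Novotn\'y \cite{FMN}. Martingale solutions with multiplicative noise were obtained by Smith \cite{Smith} in bounded domains and by Breit and Hofmanov\'a \cite{BH} on the torus. These results do not decide whether an initially positive density remains positive.

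In one dimension it does, by the work of Kazhikhov and Shelukhin \cite{KS} and of Hoff and Smoller \cite{HS}. In higher dimensions the question is already present in Hoff's construction of spherically symmetric flows \cite{Hoff}, and again in Hoff and Jenssen \cite{HJ}. Their solutions are allowed to contain an empty ball about the origin, and it is left undecided whether this ball can have positive radius. Xin and Yuan \cite{XY} exclude the formation of vacuum away from the center. DeVault, Gremaud and Jenssen \cite{DGJ} study the problem numerically and report evidence of cavitation. Novotn\'y and Pokorn\'y \cite{NP} show that the volume of the vacuum is continuous in time.

The closest rigorous result known to us is that of Germain and Iwabuchi \cite{GI}. They construct forward self-similar solutions of the heat conducting system whose density vanishes at the origin. That vacuum is a single point, and the data have infinite energy. The implosions of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} exhibit the opposite degeneracy, in which the density becomes infinite. We know of no earlier example, with constant viscosity, of a vacuum of positive volume arising from a positive density.

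\subsection{Notion of Weak Solution and Statement of the Main Result}

We use the solution concept of \cite{Smith}, and also require renormalization.

\begin{Def}\label{def}
A weak solution of \eqref{system} is a pair $(\rho,u)$, defined on a filtered probability space carrying independent Brownian motions $\beta_k$, with the following properties.
\begin{enumerate}
\item $\rho\ge0$, and $(\rho,\rho u)$ is progressively measurable with a.s.\ weakly continuous paths in $L^\gamma\times L^{2\gamma/(\gamma+1)}$. The velocity has a progressively measurable version with values in $H^1_0(D)$.
\item Almost surely $\rho(0)=1$, and the following identity holds in distributions for $b(\rho)=\rho$ and for every $b\in C^1$ with $b'$ compactly supported:
\[
\partial_tb(\rho)+\Div(b(\rho)u)+(\rho b'(\rho)-b(\rho))\Div u=0.
\]
\item For $\phi\in C_c^\infty(D;\R^3)$, almost surely and for all $t$,
\begin{align*}
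\int_D\rho u(t)\cdot\phi={}&\int_Du_0\cdot\phi+\int_0^t\!\!\int_D(\rho u\otimes u-2\mu\nabla u):\nabla\phi+(P(\rho)-\lambda\Div u)\Div\phi\\
&+\sum_k\int_0^t\!\!\int_D\rho\,\sigma_k\cdot\phi\,dx\,d\beta_k .
\end{align*}
\item The norms $|\sqrt\rho u|_{L^\infty_tL^2_x}$, $|\rho|_{L^\infty_tL^\gamma_x}$ and $|u|_{L^2_tH^1_{0,x}}$ have finite moments of all orders.
\end{enumerate}
\end{Def}

\begin{Thm}\label{main}
Assume Hypotheses \ref{H1}--\ref{H3} and let $T>0$. There exist a spherically symmetric weak solution on $[0,T]$, a continuous adapted process $R(t)\in[0,1)$ with $R(0)=0$, and a random time $\tau>0$, such that the following hold almost surely. For every $t\in[0,T]$,
\[
\rho(t,x)=0\ \text{ for }|x|<R(t),\qquad \rho(t,\cdot)\text{ is continuous and positive on }R(t)<|x|\le1 .
\]
Moreover:
\begin{enumerate}
\item If $K>\frac{27}2\nu$, then $R(t)>0$ for all $t\in(0,\tau]$, and
\begin{equation}\label{radius}
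\lim_{t\to0}\frac{R(t)}{\sqrt{t\log\log(1/t)}}=3\sqrt{\frac K2}.
\end{equation}
\item If $K<\frac{27}2\nu$, then $R(t)=0$ for all $t\in[0,\tau]$.
\end{enumerate}
If all $\sigma_k$ vanish, the solution and $\tau$ are deterministic, and the energy inequality holds.
\end{Thm}

In particular, the Hoff--Smoller theorem fails in three dimensions, even for perturbations of the rest state with arbitrarily small energy. The threshold and the law \eqref{radius} depend on neither the pressure nor the noise.

The scope of the theorem is as follows. Both alternatives hold for every limit of the scheme in Section \ref{S3}, whose initial density is exactly one. We do not prove uniqueness, so we make no claim about other weak solutions with the same data. The case $K=27\nu/2$ is not decided. Whether a bounded initial velocity can lead to vacuum also remains open.

\subsection{Outline of the Proof and Main Difficulties}

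Let $r(t,y)$ be the radius of the particle which starts at radius $y$, and put $q=y\,\partial_yr/r$. Then
\begin{equation}\label{criterion}
R(t)=r(t,Y)\exp\Big(-\int_0^Yq(t,y)\,\frac{dy}y\Big).
\end{equation}
A cavity is therefore present exactly when $q$ is integrable against $dy/y$. We prove that, for $t>0$ small,
\[
\log q(t,y)=-\Big(\frac2{27}+o(1)\Big)\frac{A(y)}\nu\qquad\text{as }y\to0 .
\]
The difficulty is that the local Reynolds number $A(y)/\nu$ tends to infinity. The solution must be followed through infinitely many scales, on none of which it is close to a linear flow.

In Section \ref{S3} we introduce a semi-discrete Lagrangian scheme, of the kind used in one dimension in \cite{CHT}. The noise is removed by the change of unknown of \cite{FMN}, so all estimates are pathwise.

Section \ref{S4} contains the main argument. We split the velocity as $u=gx+V$. The scalar $g$ solves the equation without pressure or noise, but with the coefficients of the true flow. A maximum principle keeps $g$ nonincreasing in $|x|$, so this part of the velocity can only decrease $q$. In the energy estimate for $V$, the large coefficient $g$ acts as a damping. No Gronwall factor is lost, and $V$ is negligible at every scale. After rescaling, the motion converges to a sticky particle flow, which is given by a convex envelope as in \cite{ERS,BG}. This limit produces the constant $2/27$. Since $A$ grows slowly, the compressed fluid never builds up enough pressure to interfere.

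In Section \ref{S5} we pass to the limit. We use a representation of the density going back to \cite{KS}, a weighted estimate at the origin in the spirit of \cite{JZ}, and a Skorohod representation as in \cite{Smith}.

\section{Preliminaries}

\subsection{Notation}

Replacing $(\rho,u)(t)$ by $(\rho,u/\nu)(t/\nu)$ changes $\nu$ to $1$ and $K$ to $K/\nu$, and rescales $\kappa$ and the noise. Theorem \ref{main} is invariant under this change, so \emph{we assume $\nu=1$ from now on}.

A radial field $Y(r)x/r$ is identified with the function $Y$, so that $\Div Y=r^{-2}(r^2Y)'$. We drop the factor $4\pi$ from integrals over $D$. For radial $Y\in H^1_0$ we have $\Delta Y=\nabla\Div Y$ and $|\nabla Y|_{L^2}=|\Div Y|_{L^2}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{sob}
Y(r)^2\le r^{-1}|\Div Y|_{L^2}^2 .
\end{equation}

Let $w(t,x)=\sum_k\sigma_k(x)\beta_k(t)$ and $L=\sup_{t\le T}|w(t)|_{C^1}$. By Hypothesis \ref{H3}, $w\in C^{9/20}([0,T];C^2)$ almost surely, and $L$ has exponential moments of all orders. In particular,
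\[
\tau_0=\sup\big\{t\le\min(1,T):\ |w(s)|_{C^1}\le s^{2/5}\text{ for all }s\le t\big\}
\]
is almost surely positive.

Set $B(y)=1+A(y)$ and $t_y=y^2/B(y)$. The map $y\mapsto t_y$ is continuous and increasing. By Hypothesis \ref{H2}, $B$ is comparable to $\log\log(e^e/y)$, and
\begin{equation}\label{slow}
\int_0^yB^2\leqs yB(y)^2,\qquad \lim_{y\to0}\frac{A(\eta y)}{B(y)}=1\quad\text{locally uniformly in }\eta\in(0,\infty).
\end{equation}

\subsection{A Formal Computation}

This subsection explains the constant and is not used in the proofs. Neglect pressure and noise, and treat $A$ as a large constant. The momentum equation then implies
\[
\partial_t\log q(t,y)=\frac1{r(t,y)^3}\int_0^y(r\,\partial_t^2r)(t,y')\,y'^2dy' .
\]
Inner particles are faster than outer ones, so they collect in a thin shell. Conservation of mass and radial momentum places this shell at $\varsigma(t)=3\sqrt{At/2}$. The particle $y$ moves freely until the shell reaches it, at time $y^2/(2A)$. From then on it is squeezed by the deceleration of the mass $y^3/3$ behind it. Hence
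\[
\log q(\infty,y)\approx\frac{y^3}3\int_{y^2/(2A)}^\infty\frac{\ddot\varsigma}{\varsigma^2}\,dt=-\frac2{27}A .
\]
For $A=K\log\log(1/y)$ this gives $q\approx(\log\frac1y)^{-2K/27}$, and the integral in \eqref{criterion} converges when $K>27/2$.

\section{The Approximating Scheme}\label{S3}

Fix $N\ge2$ and a path $w$. Let $y_j=j/N$. The unknowns are radii $0=r_0<r_1<\dots<r_N=1$ and velocities $U_j$, with $U_N=0$. The cell $(r_{j-1},r_j)$ has mass, volume, density and pressure
\[
m_j=\tfrac13(y_j^3-y_{j-1}^3),\qquad v_j=\tfrac13(r_j^3-r_{j-1}^3),\qquad\rho_j=m_j/v_j,\qquad P_j=P(\rho_j).
\]
For a vector $Y=(Y_1,\dots,Y_N)$ of nodal values, with the convention $r_0^2Y_0=0$, define
\[
\Div_jY=\frac{r_j^2Y_j-r_{j-1}^2Y_{j-1}}{v_j},\qquad\|Y\|^2=\sum_jm_jY_j^2,\qquad\D(Y)=\sum_jv_j(\Div_jY)^2 .
\]
As in \eqref{sob}, we have
\begin{equation}\label{dsob}
Y_j^2\le\D(Y)/r_j .
\end{equation}
Write $w_j=w(t,r_j)$, $w_j'=\partial_rw(t,r_j)$ and $F_j=\Div_jU-P_j$. Note that $\Div_jw$ is the average of $\Div w$ over a cell. For $1\le j<N$ the scheme reads
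\begin{equation}\label{scheme}
\dot r_j=U_j,\qquad m_j\Big(\frac d{dt}(U_j-w_j)+w_j'U_j\Big)=r_j^2(F_{j+1}-F_j),
\end{equation}
with $r_j(0)=y_j$ and $U_j(0)=u_0(y_j)$. It implies $\dot v_j=v_j\Div_jU$.

We repeatedly use summation by parts. For nodal values $Y_i$, cell values $\Phi_i$ and $j<N$,
\begin{equation}\label{sbp}
\sum_{i\le j}Y_ir_i^2(\Phi_{i+1}-\Phi_i)=r_j^2Y_j\Phi_{j+1}-\sum_{i\le j}v_i\Phi_i\Div_iY .
\end{equation}
If $j=N-1$ and $Y_N=0$, the right side equals $-\sum_{i\le N}v_i\Phi_i\Div_iY$.

\begin{Prop}\label{exist}
The system \eqref{scheme} has a unique solution on $[0,T]$. Its restriction to $[0,t]$ depends continuously on the restriction of $w$ to $[0,t]$. The energy $\En=\frac12\|U-w\|^2+\frac1{\gamma-1}\sum_jv_jP_j$ satisfies
\begin{equation}\label{energy}
\sup_{t\le T}\En+\int_0^T\D(U)\,dt\le Ce^{CL},
\end{equation}
with $C$ independent of $N$ and $w$. If $w=0$, then $\dot\En+\D(U)=0$.
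\end{Prop}

\begin{proof}
In the variables $(r_j,U_j-w_j)$, this is an ordinary differential equation which is continuous in time, and locally Lipschitz as long as all $v_j$ are positive. Multiply \eqref{scheme} by $U_j-w_j$ and use \eqref{sbp}:
\[
\dot\En+\D(U)=\sum_jv_j(\Div_jU-P_j)\Div_jw-\sum_jm_jw_j'U_j(U_j-w_j).
\]
The right side is at most $\frac12\D(U)+CL\En+C(L^2+L^3)$. Since $u_0$ is nonincreasing, $\|U(0)\|^2\le\int_0^1A^2dy$. Gronwall's lemma gives \eqref{energy}. The bound on $v_jP_j=\kappa m_j^\gamma v_j^{1-\gamma}$ keeps each $v_j$ away from zero, so the solution is global.
\end{proof}

For $1\le j<N$, the discrete counterpart of $q$ is $q_j=(y_j/r_j)^3/\rho_{j+1}$. It satisfies $q_j(0)=1$ and
\begin{equation}\label{qeq}
\frac d{dt}\log q_j=\Div_{j+1}U-\frac{3U_j}{r_j}.
\end{equation}
Also $(r_{j+1}/r_j)^3=1+q_j\big((1+1/j)^3-1\big)$, and therefore
\begin{equation}\label{ratio}
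\log\frac{r_{j+1}}{r_j}\le\frac{3q_j}j .
\end{equation}

\section{Compression Estimates}\label{S4}

Write $B_j=B(y_j)$ and $t_j=y_j^2/B_j$. The goal of this section is the following result.

\begin{Thm}\label{compress}
There is a deterministic $T_*>0$ with the following property. Put $\tau=\min(T_*,\tau_0)$. For each $\varepsilon>0$ there are $S\ge1$, $j_0$ and $y_*>0$, independent of $N$ and $w$, such that if $j\ge j_0$ and $y_j\le\min(y_*,\sqrt\tau)$, then $2St_j\le y_j^2$ and
\begin{equation}\label{concl}
\Big|\log q_j(t)+\frac2{27}B_j\Big|\le\varepsilon B_j\quad\text{for }St_j\le t\le\tau,\qquad\Big|\frac{r_j(St_j)}{y_j}-3\sqrt{\frac S2}\Big|\le\varepsilon .
\end{equation}
\end{Thm}

The proof is a continuity argument. Call $\theta\in(0,\tau]$ \emph{admissible} if
\begin{equation}\label{boot}
P_j(t)\le t^{-1/10},\qquad r_j(t)\ge y_j^{3/4}t^{1/7}\qquad\text{for }0<t\le\theta,\ 1\le j\le N .
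\end{equation}
For fixed $N$, all sufficiently small $\theta$ are admissible. Until Section \ref{close} we work on $[0,\theta]$ with $\theta$ admissible. Implicit constants are independent of $N$, $j$, $w$, $\theta$ and $T_*<1$. Since $|w|_{C^1}\le1$ on $[0,\tau_0]$, the proof of \eqref{energy} gives $\|U\|\leqs1$ there.

\subsection{A Monotone Comparison Field}

Given the radii $r_j(t)$ of the true solution, define $g_j$ and $G_j=r_jg_j$ by $g_N=0$, $G_j(0)=u_0(y_j)$ and
\begin{equation}\label{geq}
m_jr_j(\dot g_j+g_j^2)=r_j^2(\Div_{j+1}G-\Div_jG),\qquad1\le j<N .
\end{equation}
Set
\[
V=U-G,\qquad Z=V-w,\qquad H_j=3g_j-\Div_{j+1}G .
\]
Since $\dot r_j=U_j$, the left side of \eqref{geq} equals $m_j(\dot G_j-g_jV_j)$. Subtracting \eqref{geq} from \eqref{scheme} gives
\begin{equation}\label{Zeq}
m_j(\dot Z_j+g_jV_j+w_j'U_j)=r_j^2(\Phi_{j+1}-\Phi_j),\qquad\Phi_j=\Div_jV-P_j,\qquad Z(0)=0 .
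\end{equation}

\begin{Lem}\label{mono}
The solution of \eqref{geq} exists on $[0,T]$. It satisfies $1/t\ge g_1\ge g_2\ge\dots\ge g_N=0$ and $H_j\ge0$.
\end{Lem}

\begin{proof}
Let $d_j=g_j-g_{j+1}$ and $d_0=0$. Direct computation gives
\[
H_j=\frac{r_{j+1}^3}{v_{j+1}}d_j,\qquad 3g_j-\Div_jG=\frac{r_{j-1}^3}{v_j}d_{j-1}.
\]
Thus \eqref{geq} has the form $\dot g_j+g_j^2=-a_jd_j+b_jd_{j-1}$ with $a_j,b_j\ge0$. Viewed as a linear system for $g$, it has nonnegative off-diagonal coefficients. Hence $g_j\ge0$, and in particular $d_{N-1}\ge0$. For $j\le N-2$,
\[
\dot d_j=-(g_j+g_{j+1}+a_j+b_{j+1})d_j+b_jd_{j-1}+a_{j+1}d_{j+1}.
\]
This system also has nonnegative off-diagonal coefficients, and $d_j(0)\ge0$ by Hypothesis \ref{H2}. Hence $d_j\ge0$. Finally $\dot g_1\le-g_1^2$, which gives $g_1\le1/t$ and global existence.
\end{proof}

\subsection{Estimates for the Remainder}

\begin{Lem}\label{rem}
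If $T_*$ is small enough, then for $t\le\theta$
\begin{equation}\label{Vest}
\|V\|^2+\|Z\|^2+\int_0^t\big(\D(V)+\D(Z)\big)ds\leqs t^{4/5},\qquad r_j(t)\ge\tfrac12y_j .
\end{equation}
\end{Lem}

\begin{proof}
Multiplying \eqref{Zeq} by $Z_j$ gives
\[
\frac12\frac d{dt}\|Z\|^2+\D(Z)=\sum_jv_j(P_j-\Div_jw)\Div_jZ-\sum_jm_jg_jV_jZ_j-\sum_jm_jw_j'U_jZ_j .
\]
By \eqref{boot}, the first sum is at most $\frac12\D(Z)+Ct^{-1/5}$. Since $0\le g_j\le1/t$,
\[
-g_jV_jZ_j=-g_j(Z_j^2+w_jZ_j)\le\tfrac14g_jw_j^2\leqs t^{-1/5}.
\]
The last sum is $O(1+\|Z\|^2)$. This proves the bounds for $Z$, and those for $V=Z+w$ follow. In particular,
\begin{equation}\label{VL1}
\int_0^t\D(V)^{1/2}ds\leqs t^{9/10}.
\end{equation}

Since $G_j\ge0$, \eqref{dsob} gives $\frac d{dt}r_j^{3/2}\ge-\frac32\D(V)^{1/2}$. If $y_j\ge t^{4/7}$, it follows that $r_j^{3/2}\ge y_j^{3/2}(1-Ct^{3/70})$, so $r_j\ge y_j/2$ for small $T_*$. If $y_j<t^{4/7}$, then \eqref{boot} gives $r_j\ge y_j$.
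\end{proof}

The next lemma shows that $V$ has almost no effect on the compression of any particle.

\begin{Lem}\label{logq}
For $t\le\theta$ and $1\le j<N$,
\[
\Big|\log q_j(t)+\int_0^tH_j\,ds\Big|\leqs t^{1/10}.
\]
\end{Lem}

\begin{proof}
By \eqref{qeq}, we must bound the time integral of $\Div_{j+1}V-3V_j/r_j$. Apply \eqref{sbp} to \eqref{Zeq} with $Y_i=r_i$, for which $\Div_iY=3$:
\[
\Div_{j+1}V-\frac{3V_j}{r_j}=P_{j+1}-\frac3{r_j^3}\sum_{i\le j}v_iP_i+\frac1{r_j^3}\sum_{i\le j}m_ir_i(\dot Z_i+g_iV_i+w_i'U_i).
\]
The two pressure terms are $O(t^{-1/10})$. Integration by parts in time gives
\[
\int_0^t\frac1{r_j^3}\sum_{i\le j}m_ir_i\dot Z_i\,ds=\frac1{r_j^3}\sum_{i\le j}m_ir_iZ_i\Big|_{s=t}-\int_0^t\frac1{r_j^3}\sum_{i\le j}m_i\Big(U_i-\frac{3r_i}{r_j}U_j\Big)Z_i\,ds .
\]
In the last integral write $U=G+V$. For $i\le j$ we have $G_i,G_j\le r_j/s$. By \eqref{dsob}, also $V_i^2,V_j^2\le\D(V)/r_i$ and $Z_i^2\le\D(Z)/r_i$. Moreover, \eqref{boot} gives, for any nodal vector $Y$,
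\begin{equation}\label{weights}
\frac1{r_j^2}\sum_{i\le j}m_i|Y_i|\le\frac{y_j^{3/2}}{r_j^2}\|Y\|\le s^{-2/7}\|Y\|,\qquad\frac1{r_j^3}\sum_{i\le j}\frac{m_i}{r_i}\leqs s^{-4/7}.
\end{equation}
The quantity to be estimated is therefore bounded by a constant times
\[
t^{-2/7}\|Z(t)\|+\int_0^t\Big[s^{-1/10}+s^{-9/7}\big(\|Z\|+\|V\|\big)+s^{-2/7}\|U\|+s^{-4/7}\big(\D(V)+\D(Z)\big)\Big]ds .
\]
Use \eqref{Vest}, with a dyadic decomposition in time for the last term. The total is $O(t^{4/35})$, and $4/35>1/10$.
\end{proof}

\subsection{The Sticky Particle Limit}

It remains to compute $\int H_j\,dt$. For the fluid inside the $j$th node, introduce
\[
E_j=\sum_{i\le j}m_iG_i^2,\qquad I_j=\sum_{i\le j}m_ir_iG_i\ge0,\qquad Q_j=\sum_{i\le j}v_i(\Div_iG-3g_j)^2 .
\]

\begin{Lem}\label{crude}
For $t\le\theta$ and $1\le j<N$,
\begin{equation}\label{inner}
E_j(t)+\int_0^tQ_j\,ds\leqs y_jB_j^2+t^{4/5},\qquad\int_0^tH_j\,ds\leqs B_j .
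\end{equation}
If $S\ge1$ and $St_j\le\theta$, then, with a constant independent of $S$,
\begin{equation}\label{tail}
\int_{St_j}^\theta H_j\,ds\leqs\frac{B_j}S+1 .
\end{equation}
\end{Lem}

\begin{proof}
Apply \eqref{sbp} to \eqref{geq} with $Y=G$. The volume average of $\Div_iG$ over the first $j$ cells is $3g_j$, so
\[
\tfrac12\dot E_j+Q_j+r_j^3g_jH_j=\sum_{i\le j}m_ig_iG_iV_i\le t^{-1}E_j^{1/2}\|V\|\leqs t^{-3/5}E_j^{1/2}.
\]
We have $g_jH_j\ge0$, and $E_j(0)\le\int_0^{y_j}A^2\leqs y_jB_j^2$. The first estimate in \eqref{inner} follows.

With $Y_i=r_i$, the same formula gives
\[
r_j^3H_j=-\dot I_j+E_j+2\sum_{i\le j}m_iG_iV_i .
\]
Divide by $r_j^3$ and integrate by parts over $[a,b]$. Discarding the nonpositive terms $-I_j(b)/r_j(b)^3$ and $-3g_jI_j/r_j^3$, we find
\begin{equation}\label{virial}
\int_a^bH_j\,ds\le\frac{I_j(a)}{r_j(a)^3}+\int_a^b\Big[\frac{E_j}{r_j^3}+\frac{3|V_j|I_j}{r_j^4}+\frac2{r_j^3}\sum_{i\le j}m_iG_i|V_i|\Big]ds .
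\end{equation}
By \eqref{weights}, the last term in the bracket is $O(s^{-9/7}\|V\|)$, and its integral is $O(1)$. For the other terms we use $r_j\ge y_j/2$ and \eqref{dsob}.

For $s\le t_j$ we have $E_j\leqs y_jB_j^2$, and hence $I_j\leqs r_jy_j^2B_j$. So for $a=0$ and $b\le t_j$, the other three terms in \eqref{virial} are bounded by a constant times
\[
B_j+t_jB_j^2y_j^{-2}+B_jy_j^{-3/2}t_j^{9/10}\leqs B_j .
\]
For later times we use $g_i\le1/s$, which gives $I_j\le y_j^3r_j^2/s$ and $E_j\le y_j^3r_j^2/s^2$. So for $a=St_j$, the same three terms are bounded by a constant times
\[
\frac{y_j^2}{St_j}+y_j^{1/2}\int_{t_j}^\theta s^{-1}\D(V)^{1/2}ds\leqs\frac{B_j}S+y_j^{1/2}t_j^{-1/10}\leqs\frac{B_j}S+1 .
\]
Here \eqref{VL1} was used on dyadic intervals. This proves \eqref{tail}, and the case $S=1$ completes the proof of \eqref{inner}.
\end{proof}

\begin{Lem}\label{sticky}
Fix $S\ge1$. Consider any sequence of choices of $(N,w,\theta,j)$ such that $\theta$ is admissible, $2St_j\le\theta$, $j\to\infty$ and $y_j\to0$. Along this sequence,
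\[
\frac1{B_j}\int_0^{St_j}H_j\,dt\to\frac2{27}\big(1-(2S)^{-3/2}\big),\qquad\frac{r_j(St_j)}{y_j}\to3\sqrt{\frac S2}.
\]
\end{Lem}

\begin{proof}
Write $y=y_j$ and $B=B_j$. We use the rescaled time $s=t/t_j\in[0,2S]$, the rescaled label $\eta$, and the rescaled mass $z=\eta^3/3$. To $\eta>0$ we associate the index $k=\lceil\eta j\rceil$, and we set
\[
\hat r(s,z)=\frac{r_k(st_j)}y,\qquad X(s,z)=\int_0^z\hat r(s,z')\,dz' .
\]
The function $X$ is convex in $z$. At $\eta=k/j$ it equals $y^{-4}\sum_{i\le k}m_ir_i$. All estimates below are uniform in $s$ and locally uniform in $\eta\in(0,\infty)$.

\emph{Step 1: compactness.} By \eqref{inner} and \eqref{Vest},
\begin{equation}\label{mom}
\sum_{i\le2k}m_i|U_i|\leqs y^{3/2}\big(E_{2k}^{1/2}+\|V\|\big)\leqs y^2B .
\end{equation}
The radius $r_k$ is at most the mass average of $r_i$ over $k<i\le2k$. Integrating \eqref{mom} over a time of order $y^2/B$ gives $r_k\leqs y$. Thus $\eta/2\le\hat r\leqs1$. Together with \eqref{mom}, this shows that $X$ is locally Lipschitz on $[0,2S]\times[0,\infty)$, uniformly along the sequence. Let $X_\infty$ be any locally uniform limit.

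\emph{Step 2: balance of radial momentum.} Apply \eqref{sbp} to \eqref{geq} with $Y_i=1$:
\[
\frac d{dt}\sum_{i\le k}m_iG_i=-r_k^2H_k-\sum_{i\le k}(r_i^2-r_{i-1}^2)(\Div_iG-3g_k)+\sum_{i\le k}m_ig_iV_i .
\]
Since $(r_i^2-r_{i-1}^2)^2\le4v_i(r_i-r_{i-1})$, the first sum on the right is bounded by $2(r_kQ_k)^{1/2}$. By \eqref{inner}, its time integral is $O(y^2B^{1/2})$. The time integral of the second sum is $O(y^{3/2}t_j^{2/5})$, and so is $\sum_{i\le k}m_iV_i$. All these errors are $o(y^2B)$. By \eqref{slow}, $(y^2B)^{-1}\sum_{i\le k}m_iG_i(0)\to\eta^2/2$. Integrating twice in time, we obtain
\begin{equation}\label{Xeq}
X(s,z)=X_0(s,z)-\int_0^s\Pi_k(s')\,ds'+o(1),
\end{equation}
where
\[
X_0(s,z)=\frac{\eta^4}4+\frac{s\eta^2}2,\qquad\Pi_k(s)=\frac1B\int_0^{st_j}\frac{r_k^2}{y^2}H_k\,dt .
\]
By Lemma \ref{mono}, $\Pi_k$ is nonnegative and nondecreasing. In particular $X_\infty\le X_0$.

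\emph{Step 3: identification of the limit.} Fix $s$, and let $J\subset(0,\infty)$ be a compact interval on which $X_\infty(s,\cdot)<X_0(s,\cdot)$. By \eqref{Xeq} and $r_k\leqs y$, there is $c>0$ such that eventually $\int_0^{st_j}H_k\,dt\ge cB$ for all indices $k$ associated with $J$. Lemma \ref{logq} gives $q_k\leqs e^{-cB}$ for these indices. By \eqref{ratio}, the oscillation of $\hat r(s,\cdot)$ over $J$ tends to zero.

Hence $X_\infty(s,\cdot)$ is affine on each component of $\{X_\infty<X_0\}$. These components are bounded, because $\partial_zX_\infty\ge\eta/2$. At their endpoints, including possibly $z=0$, we have $X_\infty=X_0$. It follows that every convex minorant of $X_0(s,\cdot)$ lies below $X_\infty(s,\cdot)$. Thus $X_\infty$ is the convex envelope of $X_0$ in $z\in[0,\infty)$, and the whole sequence converges.

The ratio $X_0/z=\frac34\eta+\frac{3s}{2\eta}$ has its minimum $3\sqrt{s/2}$ at $\eta=\sqrt{2s}$. Beyond this point $\partial_zX_0=\eta+s/\eta$ is increasing. Therefore
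\[
\partial_zX_\infty=\begin{cases}3\sqrt{s/2},&\eta\le\sqrt{2s},\\ \eta+s/\eta,&\eta\ge\sqrt{2s}.\end{cases}
\]

\emph{Step 4: the particle $\eta=1$.} The limit is $C^1$ in $z$, and $X$ is convex in $z$. So $r_j(st_j)/y$ converges to $\partial_zX_\infty(s,\frac13)$, uniformly in $s$. For $s\ge\frac12$ this limit is $3\sqrt{s/2}$, which proves the second claim. By \eqref{Xeq},
\[
\int_0^s\Pi_j\,ds'\to(X_0-X_\infty)(s,\tfrac13)=\Big(\sqrt{\tfrac s2}-\tfrac12\Big)_+^2 .
\]
The left side is convex in $s$ and the limit is $C^1$, so the derivatives converge on $(0,2S)$. Hence the measures $d\Pi_j$ converge weakly on $[0,S]$ to the second derivative of the limit, which is $(4\sqrt2)^{-1}s^{-3/2}1_{\{s>1/2\}}\,ds$. We conclude that
\[
\frac1B\int_0^{St_j}H_j\,dt=\int_0^S\frac{y^2}{r_j^2}\,d\Pi_j\to\int_{1/2}^S\frac2{9s}\,\frac{s^{-3/2}}{4\sqrt2}\,ds=\frac2{27}\big(1-(2S)^{-3/2}\big).\qedhere
\]
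\end{proof}

\subsection{Conclusion of the Proof}\label{close}

\begin{proof}[Proof of Theorem \ref{compress}]
We first prove the conclusion with $\tau$ replaced by an arbitrary admissible $\theta$. Given $\varepsilon$, choose $S$ so that $C/S+(2S)^{-3/2}\le\varepsilon/4$, where $C$ is the constant in \eqref{tail}. Take $y_*$ so small that $B(y_*)\ge2S$. Then $y_j\le\min(y_*,\sqrt\theta)$ implies $2St_j\le y_j^2\le\theta$.

Lemma \ref{sticky} holds along every sequence. So, for $j_0$ large and $y_*$ small, both of its limits are attained up to $\varepsilon/4$, uniformly in $N$, $w$ and $\theta$. Combine this with \eqref{tail} and Lemma \ref{logq}, and decrease $y_*$ until the $O(1)$ terms are below $\varepsilon B_j/4$. This gives \eqref{concl} up to time $\theta$.

It remains to show that $\tau$ is admissible when $T_*$ is small. By continuity, it suffices to improve both inequalities in \eqref{boot} by a factor of two on any admissible interval.

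\emph{The pressure.} Put $b=1/(20\gamma)$. By Lemma \ref{logq} and \eqref{inner}, $1/q_j\leqs e^{CB_j}\leqs y_j^{-b}$. By \eqref{boot} and \eqref{Vest},
\[
(y_j/r_j)^3\leqs\min\big(1,y_j^{3/4}t^{-3/7}\big)\le y_j^bt^{-b}.
\]
Hence $\rho_{j+1}=(y_j/r_j)^3/q_j\leqs t^{-b}$. Also $\rho_1=(y_1/r_1)^3\le8$. Thus $P_j\le Ct^{-1/20}\le\frac12t^{-1/10}$ for small $T_*$.

\emph{The radii.} We claim that $r_j\gtrsim y_j^{3/4}t^{1/8}$. If $y_j\ge\sqrt t/2$, this follows from $r_j\ge y_j/2$. Otherwise let $k=\lfloor N\sqrt t\rfloor$. Then $\sqrt t/2\le y_k\le\sqrt t$, so $r_k\ge\sqrt t/4$.

Apply the first part of the proof with $\varepsilon=1/27$ and $\theta=t$. For small $T_*$ it gives $q_i(t)\le e^{-B_i/27}\le1/12$ whenever $j_0\le i\le k$. For $i<j_0$ we have $q_i\leqs1$ by Lemma \ref{logq}. Summing \eqref{ratio},
\[
\log\frac{r_k}{r_j}\le C+\frac14\log\frac kj,\qquad\text{so}\qquad r_j\gtrsim y_j^{1/4}t^{3/8}\ge y_j^{3/4}t^{1/8}.
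\]
This proves the claim. For small $T_*$ it gives $r_j\ge2y_j^{3/4}t^{1/7}$.
\end{proof}

\section{Proof of the Main Result: $N\to\infty$}\label{S5}

Let $\rho^N$ and $F^N$ equal $\rho_j$ and $F_j$ on the $j$th cell. Let $u^N$ be the radial $H^1_0$ field whose divergence on that cell is $\Div_jU$, so that $u^N(t,r_j)=U_j$. Define $r^N(t,y)$ by requiring that $r^N(t,y_j)=r_j(t)$ and that $(r^N)^3$ be affine in $y^3$ on each $[y_{j-1},y_j]$. Then
\begin{equation}\label{lagr}
\partial_tr^N=u^N(t,r^N),\qquad\rho^N(t,r^N)\,(r^N)^2\partial_yr^N=y^2 .
\end{equation}
Thus $(\rho^N,u^N)$ solves the continuity equation exactly, also in renormalized form. Finally, put $U^N(t,y)=U_j(t)$ for $y\in(y_{j-1},y_j]$.

For bounded $\phi\in C^1((0,1])$ with $\phi(1)=0$, \eqref{scheme} and \eqref{sbp} give
\begin{equation}\label{weak}
\frac d{dt}\sum_jm_j(U_j-w_j)\phi(r_j)=\sum_jm_jU_j\big[(U_j-w_j)\phi'(r_j)-w_j'\phi(r_j)\big]-\int_DF^N\Div\phi .
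\end{equation}

\subsection{$N\to\infty$ Compactness Step}

In this subsection and the next, the $N$th scheme is driven by a deterministic path $w^N$, with $w^N\to w$ in $C([0,T];C^1)$. Constants may depend on $T$ and on a bound for these paths.

\begin{Prop}\label{compact}
Along a subsequence the following hold.
\begin{enumerate}
\item $r^N\to r$ and $\partial_yr^N\to\partial_yr$ locally uniformly on $[0,T]\times(0,1]$. Both limits are continuous and positive. The function $R(t)=r(t,0+)$ is continuous, and $R(0)=0$.
\item $\rho^N\to\rho$ in $L^\gamma((0,T)\times D)$, where $\rho=0$ for $|x|\le R(t)$ and $\rho(t,r)\,r^2\partial_yr=y^2$ for $y>0$.
\item $u^N\to u$ weakly in $L^2_tH^1_{0,x}$, and $U^N\to\partial_tr=u(t,r)$ strongly in $L^2(dt\,y^2dy)$.
\end{enumerate}
\end{Prop}

\begin{proof}
By \eqref{energy}, \eqref{lagr} and \eqref{sob}, the functions $(r^N)^{3/2}$ are bounded in $C^{1/2}_t$, uniformly in $y$. The $L^\gamma$ bound on the density and H\"older's inequality give $r^N\ge c(\bar y)>0$ for $y\ge\bar y>0$.

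\emph{Step 1: the density.} Let $\Psi_k(t)=\int_0^tF_k\,ds$. Solving $\frac d{dt}\log\rho_k=-F_k-\kappa\rho_k^\gamma$ gives
\begin{equation}\label{rep}
\rho_k(t)^{-\gamma}=e^{\gamma\Psi_k(t)}+\kappa\gamma\int_0^te^{\gamma(\Psi_k(t)-\Psi_k(s))}ds .
\end{equation}
Multiply \eqref{scheme} by $Y_i=r_i^{-2}1_{\{i\ge k\}}-r_i$. Here $Y_N=0$ and $v_i\Div_iY=\delta_{ik}-3v_i$. Since $\sum_iv_i\Div_iU=0$, we obtain
\begin{equation}\label{flux}
F_k=-3\sum_iv_iP_i-\frac d{dt}\sum_im_iY_i(U_i-w_i)+\sum_im_i\big[\dot Y_i(U_i-w_i)-Y_iw_i'U_i\big],
\end{equation}
where $\dot Y_i=-(2r_i^{-3}1_{\{i\ge k\}}+1)U_i$. By \eqref{energy}, it follows that $|\Psi_k(t)-\Psi_k(s)|\le C(\delta)$ whenever $r_k\ge\delta$ on $[s,t]$.

Suppose $r_k(t)\ge2\delta$. Then $r_k\ge\delta$ on $[(t-h)_+,t]$ for some $h=h(\delta)>0$. We bound \eqref{rep} from below by its first term if $t\le h$, and by its second term otherwise. This gives
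\begin{equation}\label{upper}
\rho^N(t,x)\le C(\delta)\qquad\text{for }|x|\ge2\delta .
\end{equation}

For labels $y_k\ge\bar y$, the function $\Psi_k$ is bounded on all of $[0,T]$, so $\rho_k$ is bounded above and below. If $\bar y\le y_k<y_l$, the difference of \eqref{flux} for $k$ and $l$ involves only $k\le i<l$. By \eqref{energy} and \eqref{dsob}, we get $|\Psi_k-\Psi_l|\le C(\bar y)(y_l-y_k)^{1/2}$. By \eqref{rep}, the same estimate holds for $\rho_k-\rho_l$.

The time derivative of $\log\rho^N(t,r^N(t,y))$ is bounded in $L^2((0,T)\times(\bar y,1))$. Averaging over short intervals in $y$ then gives a common modulus of continuity in $(t,y)$, up to an error which vanishes with $1/N$. The Arzel\`a--Ascoli argument and \eqref{lagr} prove part 1. The function $R^{3/2}$ inherits the $C^{1/2}$ bound.

\emph{Step 2: small labels.} Take $\phi=r^{1/2}-r$ in \eqref{weak}. Then $\phi'=\frac12r^{-1/2}-1$ and $\Div\phi=\frac52r^{-1/2}-3\in L^2(D)$. Since $|w_j|\leqs r_j$, the estimate \eqref{energy} yields
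\[
\int_0^T\Big[\sum_jm_jU_j^2r_j^{-1/2}+\int_DP(\rho^N)|x|^{-1/2}\Big]dt\le C .
\]
We use this where the radius is below $2\delta$, and we use \eqref{dsob} and \eqref{upper} elsewhere:
\begin{equation}\label{small}
\int_0^T\sum_{y_j\le\bar y}\big(m_jU_j^2+v_jP_j\big)dt\le C\delta^{1/2}+C(\delta)\bar y^3 .
\end{equation}
So the labels below $\bar y$ carry arbitrarily little energy, uniformly in $N$. Together with the uniform convergence of Step 1, this proves part 2.

\emph{Step 3: the velocity.} The weak convergence of $u^N$ follows from \eqref{energy}. Consider the step function in $y$ with values $U_j-w_j$. On $(\bar y,1)$ it is bounded in $L^2_t(BV_y)$, by \eqref{energy}. Its time derivative is bounded in $L^2_tH^{-1}_y$. Indeed, test \eqref{scheme} with the cell averages of a function in $H^1_0(\bar y,1)$, and use \eqref{sbp} and the bounds of Step 1.

Lemma \ref{AL} gives strong convergence of $U^N$ in $L^2((0,T)\times(\bar y,1))$, and \eqref{small} extends it to all labels. On $(\bar y,1)$ the difference $U^N-\partial_tr^N$ is $O(1/N)$ in $L^2$. Passing to the limit in \eqref{lagr}, with part 1, identifies the limit as $\partial_tr=u(t,r)$.
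\end{proof}

\subsection{$N\to\infty$ Identification Step}

\begin{Lem}\label{ident}
The limit $(\rho,u)$ satisfies part 2 of Definition \ref{def}, and $(\rho,\rho u)$ is weakly continuous in $L^\gamma\times L^{2\gamma/(\gamma+1)}$. For $\phi\in C_c^\infty(D;\R^3)$ and all $t$,
\begin{equation}\label{path}
\begin{split}
\int_D\rho(u-w)(t)\cdot\phi=\int_Du_0\cdot\phi+\int_0^t\!\!\int_D\Big[&\rho(u-w)\cdot(u\cdot\nabla)\phi-\rho\,(u\cdot\nabla)w\cdot\phi\\
&+(P(\rho)-\Div u)\Div\phi\Big].
\end{split}
\end{equation}
The three norms in part 4 of Definition \ref{def} are bounded by $Ce^{CL}$, with $C$ independent of $w$. If all $w^N$ vanish, the energy inequality holds.
\end{Lem}

\begin{proof}
The measure $\rho(t)r^2dr$ is the image of $y^2dy$ under $r(t,\cdot)$, and $\partial_tr=u(t,r)$. This gives the continuity equation and the weak continuity of $\rho$. The renormalized equation passes to the limit because $\rho^N$ converges strongly and $u^N$ converges weakly in $L^2_tH^1_x$.

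By symmetry, \eqref{path} is unchanged when $\phi$ is replaced by its average over the orthogonal group. So we may take $\phi$ radial. Proposition \ref{compact} then allows us to pass to the limit in every term of \eqref{weak}. The sums on the left of \eqref{weak} are equicontinuous in time. Their limits are bounded by $C(\int_D\rho|\phi|^2)^{1/2}\le C|\phi|_{L^{2\gamma/(\gamma-1)}}$. This gives the weakly continuous version of the momentum, and \eqref{path} for all $t$.

The norm bounds follow from \eqref{energy} by lower semicontinuity. The discrete energies converge in $L^1(0,T)$, and their initial values do not exceed the energy of the data. When $w^N=0$, the identity in Proposition \ref{exist} therefore yields the energy inequality, in both integral and differential form.
\end{proof}

\subsection{Conclusion of the Proof of Theorem \ref{main}}

\emph{Construction of the martingale solution.} Drive each scheme by the random path $w=\sum_k\sigma_k\beta_k$, and consider $((\beta_k)_k,w,\tau,r^N,u^N)$ in the space
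\[
C([0,T])^{\mathbb N}\times C([0,T];C^1)\times[0,1]\times C_{\rm loc}([0,T]\times(0,1])\times[L^2_tH^1_{0,x}]_{\rm weak}.
\]
The law of the first three components does not depend on $N$. On $\{L\le M\}$, the last two lie in a compact set, by the estimates in Proposition \ref{compact}. So the laws are tight.

Theorem \ref{Jak} provides copies of a subsequence which converge almost surely. We denote the limit by $((\beta_k)_k,w,\tau,r,u)$. Then $\tau>0$ and $w=\sum_k\sigma_k\beta_k$ almost surely. The copies still solve \eqref{scheme}, since the solution is a measurable function of the driving path. Proposition \ref{compact} and Lemma \ref{ident} apply to almost every realization. All limits there are determined by $(r,u)$, so the further subsequence plays no role.

Take the completed filtration generated by the restrictions of $((\beta_k)_k,r,u)$ to $[0,t]$. For each $N$, the Brownian increments after time $t$ are independent of these restrictions, by Proposition \ref{exist}. This property passes to the limit, so the $\beta_k$ are Brownian motions for the filtration. The processes $\rho$, $\rho u$ and $R$ are adapted. Backward time averages provide a progressively measurable version of $u$.

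By the continuity equation and It\^o's product rule,
\[
\int_D\rho w(t)\cdot\phi=\sum_k\int_0^t\!\!\int_D\rho\,\sigma_k\cdot\phi\,dx\,d\beta_k+\int_0^t\!\!\int_D\rho u\cdot\nabla(w\cdot\phi).
\]
Add this to \eqref{path}. Since $u$ is curl free and $\nu=1$, the result is the momentum equation of Definition \ref{def}. The moment bounds hold because $L$ has all exponential moments. The description of $\rho$ in terms of $R$ is contained in Proposition \ref{compact}. If all $\sigma_k$ vanish, this probabilistic step is not needed.

\emph{The cavity.} Let $q=y\,\partial_yr/r=(y/r)^3/\rho$. If $y_j\to y>0$ as $N\to\infty$, then $j\to\infty$ and $q_j(t)\to q(t,y)$ uniformly in $t$. So Theorem \ref{compress} passes to the limit. For each $\varepsilon>0$ there is $S\ge1$ such that, for all sufficiently small $y$,
\begin{equation}\label{final}
e^{-(\frac2{27}+\varepsilon)B(y)}\le q(t,y)\le e^{-(\frac2{27}-\varepsilon)B(y)}\quad\text{for }St_y\le t\le\tau,\qquad\Big|\frac{r(St_y,y)}y-3\sqrt{\frac S2}\Big|\le\varepsilon .
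\end{equation}
Recall that $e^{-B(y)}=(\log\frac1y)^{-K+o(1)}$.

Suppose $K<27/2$, and choose $\varepsilon$ with $(\frac2{27}+\varepsilon)K<1$. For every $t\in(0,\tau]$ the integral in \eqref{criterion} diverges. Hence $R(t)=0$.

Suppose $K>27/2$, and take any $\varepsilon$ with $(\frac2{27}-\varepsilon)K>1$. For every $t\in(0,\tau]$ the integral in \eqref{criterion} converges. Hence $R(t)>0$.

To obtain \eqref{radius}, define $Y=Y(t)$ for small $t$ by $St_Y=t$. Then $Y=\sqrt{tB(Y)/S}\to0$ as $t\to0$. The bounds on $q(t,y)$ in \eqref{final} hold for all $y\le Y$, so $\int_0^Yq\,dy/y\to0$. By \eqref{criterion} and the last estimate in \eqref{final},
\[
\limsup_{t\to0}\Big|\frac{R(t)}{\sqrt{tB(Y)}}-\frac3{\sqrt2}\Big|\le\varepsilon .
\]
Finally, $\log(1/Y)\sim\frac12\log(1/t)$, and so $B(Y)\sim K\log\log(1/t)$. Letting $\varepsilon\to0$ proves \eqref{radius}. \qed

\appendix
\section{Two Compactness Results}

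\begin{Thm}[Jakubowski \cite{Jak}]\label{Jak}
Let $\mathcal X$ be a topological space whose points are separated by countably many continuous real functions. Every tight sequence of Borel probability measures on $\mathcal X$ has a subsequence which consists of the laws of almost surely convergent random variables on a single probability space.
\end{Thm}

\begin{Lem}[Aubin--Lions; see \cite{Simon}]\label{AL}
Let $\mathcal X_0\subset\mathcal X\subset\mathcal X_1$ be Banach spaces, with the first embedding compact and the second continuous. A sequence which is bounded in $L^2(0,T;\mathcal X_0)$, and whose time derivatives are bounded in $L^2(0,T;\mathcal X_1)$, is relatively compact in $L^2(0,T;\mathcal X)$.
\end{Lem}

\begin{thebibliography}{99}
\bibitem{BH} D. Breit and M. Hofmanov\'a, Stochastic Navier--Stokes equations for compressible fluids, \emph{Indiana Univ. Math. J.} 65 (2016).
\bibitem{BG} Y. Brenier and E. Grenier, Sticky particles and scalar conservation laws, \emph{SIAM J. Numer. Anal.} 35 (1998).
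\bibitem{CHT} G.-Q. Chen, D. Hoff and K. Trivisa, Global solutions of the compressible Navier--Stokes equations with large discontinuous initial data, \emph{Comm. Partial Differential Equations} 25 (2000).
\bibitem{DGJ} K. J. DeVault, P. A. Gremaud and H. K. Jenssen, Numerical investigation of cavitation in multidimensional compressible flows, \emph{SIAM J. Appl. Math.} 67 (2007).
\bibitem{ERS} W. E, Yu. G. Rykov and Ya. G. Sinai, Generalized variational principles, global weak solutions and behavior with random initial data for systems of conservation laws arising in adhesion particle dynamics, \emph{Comm. Math. Phys.} 177 (1996).
\bibitem{FMN} E. Feireisl, B. Maslowski and A. Novotn\'y, Compressible fluid flows driven by stochastic forcing, \emph{J. Differential Equations} 254 (2013).
\bibitem{FNP} E. Feireisl, A. Novotn\'y and H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, \emph{J. Math. Fluid Mech.} 3 (2001).
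\bibitem{GI} P. Germain and T. Iwabuchi, Self-similar solutions of the compressible Navier--Stokes equations, preprint (2019).
\bibitem{Hoff} D. Hoff, Spherically symmetric solutions of the Navier--Stokes equations for compressible, isothermal flow with large, discontinuous initial data, \emph{Indiana Univ. Math. J.} 41 (1992).
\bibitem{HJ} D. Hoff and H. K. Jenssen, Symmetric nonbarotropic flows with large data and forces, \emph{Arch. Ration. Mech. Anal.} 173 (2004).
\bibitem{HS} D. Hoff and J. Smoller, Non-formation of vacuum states for compressible Navier--Stokes equations, \emph{Comm. Math. Phys.} 216 (2001).
\bibitem{HPZ} G. Hong, H. Peng and C. Zhu, Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier--Stokes system on tori for $\gamma>4/3$, arXiv:2611.25843.
\bibitem{Jak} A. Jakubowski, The almost sure Skorokhod representation for subsequences in nonmetric spaces, \emph{Theory Probab. Appl.} 42 (1997).
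\bibitem{JZ} S. Jiang and P. Zhang, On spherically symmetric solutions of the compressible isentropic Navier--Stokes equations, \emph{Comm. Math. Phys.} 215 (2001).
\bibitem{KS} A. V. Kazhikhov and V. V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, \emph{J. Appl. Math. Mech.} 41 (1977).
\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol.~2: Compressible Models}, Oxford University Press, 1998.
\bibitem{LZ} Y. Liu and P. Zhang, Compactness from fractional momentum bounds and weak solutions of the compressible Navier--Stokes equations, arXiv:2611.27830.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid II: Singularity formation, \emph{Ann. of Math.} 196 (2022).
\bibitem{NP} A. Novotn\'y and M. Pokorn\'y, Continuity equation and vacuum regions in compressible flows, \emph{J. Evol. Equ.} 21 (2021).
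\bibitem{Simon} J. Simon, Compact sets in the space $L^p(0,T;B)$, \emph{Ann. Mat. Pura Appl.} 146 (1987).
\bibitem{Smith} S. A. Smith, Random perturbations of viscous, compressible fluids: global existence of weak solutions, arXiv:1504.00951.
\bibitem{XY} Z. Xin and H. Yuan, Vacuum state for spherically symmetric solutions of the compressible Navier--Stokes equations, \emph{J. Hyperbolic Differ. Equ.} 3 (2006).
\end{thebibliography}
\end{document}
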